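\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\VV}{\mathbf{V}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\colim}{colim}

\begin{document}
\title[Strange duality and homological mirror symmetry]{Homological mirror symmetry for the strange duality of complete intersection singularities}
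\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Arnold's strange duality and its extension by Ebeling and Wall is a homological mirror symmetry in all 38 cases. The wrapped Fukaya category of the Milnor fibre of each singularity, actual or virtual, is the derived category of a projective surface with a cusp which is attached to the dual singularity. We also obtain mirrors for all members of the sixteen series which begin with the quadrangle singularities. Both results follow from a mirror theorem for contractions of negative definite anticanonical pairs.
\end{abstract}
\maketitle

\section*{Introduction}

Each of the 14 exceptional unimodal singularities carries two triples of integers, its Dolgachev and its Gabrielov numbers, and V.~I.~Arnold \cite{A} noticed an involution of the list which exchanges them. W.~Ebeling and C.~T.~C.~Wall \cite{EW} added 24 members to this \emph{strange duality}. Eight of them are the triangle isolated complete intersection singularities (ICIS) in $\CC^4$. The other sixteen are \emph{virtual}. They are the members $k=-1$ of eight series of hypersurface singularities and eight series of ICIS, whose members $k=0$ are the quadrangle singularities. Ebeling and A.~Takahashi \cite{ET2,ET3} realised the virtual singularities by global equations and obtained the duality from the Berglund--H\"ubsch transposition.

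The duality has long been regarded as a mirror symmetry. This has been made precise for lattices \cite{P,D} and for numerical invariants \cite{ET1,ET2,ET3}, and I.~Nakamura \cite{Na} related it to the duality of cusp singularities. One expects an equivalence of categories behind these facts. Y.~Lekili and K.~Ueda \cite{LU1} conjectured such an equivalence for the Milnor fibres of invertible polynomials, which include Arnold's 14 cases. They proved it for Brieskorn--Pham polynomials \cite{LU2}, and B.~Gammage \cite{Ga} treated a $\ZZ/2$-graded version. We know of no result of this kind for the other 24 cases.

Here we treat all 38 cases by one argument. To each of these singularities $S$ we attach a projective surface $X_S$ with trivial canonical sheaf and one cusp. The type of the cusp is given by the Gabrielov numbers of $S$. The surface contains a tree of $(-2)$-curves given by the Dolgachev numbers of $S$, and smoothing the cusp in the complement of this tree yields the Milnor fibre $M_S$. If $S^*$ is the dual of $S$, we show in Theorem~\ref{thm:main} that the $\ZZ$-graded wrapped and compact Fukaya categories satisfy
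\[
\cW(M_S)\simeq D^b\coh X_{S^*},\qquad \cF(M_S)\simeq \Perf X_{S^*}.
\]
We prove the same equivalences for every member $k\ge0$ of the sixteen series, with an explicit non-normal surface as mirror (Theorem~\ref{thm:series}).

Our starting point is the work of A.~Keating \cite{Ke} and of P.~Hacking and Keating \cite{HK1}. For a rational surface $Y$ with an anticanonical cycle $D$, they constructed a Lefschetz fibration whose total space is mirror to $Y\setminus D$. Normal crossing K3 surfaces were treated in \cite{HK2}. We show that \emph{repeating one vanishing cycle is mirror to contracting $D$ to a cusp}. This holds for every deformation type of negative definite pairs (Theorem~\ref{thm:hms}). It also explains where the strange duality ends. If the cusp is not a complete intersection, then its mirror is neither a Milnor fibre nor an affine variety (Theorem~\ref{thm:end}).

Sections~\ref{sec:kod} and \ref{sec:virt} describe the singularities by elliptic fibrations. In Section~\ref{sec:van} we find Lefschetz fibrations on their Milnor fibres by splitting off a simple elliptic singularity. Section~\ref{sec:con} computes the derived category of a contraction. The mirror theorem is proved in Section~\ref{sec:hms} and applied in Section~\ref{sec:sd}. Our results concern the Milnor fibres. We do not compute the Fukaya--Seidel categories of the defining polynomials.

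\section{Kodaira singularities}\label{sec:kod}

We begin with a construction from \cite{Ka,EW}. An \emph{elliptic family} $p\colon\cE\to\Delta$, over a disc or the affine line with coordinate $t$, is obtained from a relatively minimal elliptic fibration by contracting some, possibly no, components of fibres. Let $\sigma_i$ be disjoint sections along which $p$ is smooth. Let $\Sigma=\sum n_i\sigma_i$ be an effective divisor of degree $n=\sum n_i$, where $1\le n\le4$.

The algebra $\bigoplus_{m\ge0}p_*\cO(m\Sigma)$ commutes with base change and is a complete intersection $\cO_\Delta[x_0,x]/(G)$ (cf.\ \cite{La,EW}). Here $x_0$ is the section with divisor $\Sigma$. For $n=1,2,3,4$, the other variables $x$ have weights $(2,3)$, $(1,2)$, $(1,1)$, $(1,1,1)$, and $G=G(t;x_0,x)$ is an equation of degree $6$, $4$, $3$, or a pair of quadrics. We put
\[
U(\cE,\Sigma):=\{(t,x)\mid G(t;t,x)=0\}.
\]
This is the image of the surface $\{x_0=t\}$ in the total space of $\cO(-\Sigma)$ under a proper birational map. Near $\sigma_i$ that surface has coordinates $(\zeta,\nu)$ with
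\begin{equation}\label{eq:chart}
t=\zeta^{n_i}\nu,
\end{equation}
where $\zeta$ is an equation of $\sigma_i$.

Suppose that $\cE$ is smooth and that its fibres over $t\ne0$ are irreducible. Then \eqref{eq:chart} gives the following description of $U(\cE,\Sigma)$. Blow up $n_i$ times at $\sigma_i(0)$ \emph{along} the fibre $t=0$, that is, always at the point of its strict transform over $\sigma_i(0)$. If $n_i>0$, remove $\sigma_i$ and all these exceptional curves but the last. Finally contract the strict transform of the fibre.

If $\Sigma$ is reduced, the germ of $U(\cE,\Sigma)$ at the origin is a \emph{Kodaira singularity} of degree $n$. Its \emph{type} is the Kodaira type of the fibre $t=0$. The types II, III, IV give the 22 triangle hypersurface and complete intersection singularities, and the types ${\rm I}_k^*$ give the sixteen series \cite{EW}. By the Weierstrass normal forms, two fibrations of one of these types can be joined by a family of the same type, inducing any given isomorphism of the dual graphs. So, up to such deformations, a Kodaira singularity depends only on its type and on the numbers of sections through the components of multiplicity one.

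Now consider the polynomials
\begin{align*}
P_1&=u^2(1-u)-v^2, & P_2&=v(1-u^2-v),\\
P_3&=uv(1-u-v), & P_4&=uv(1-u)(1-v).
\end{align*}
Let $\cE_\ell$ be the family of the closures of the curves $P_\ell=t$ in $Y_\ell$, where $Y_\ell=\PP^2$ for $\ell\le3$ and $Y_4=\PP^1\times\PP^1$. The zero fibre is an anticanonical cycle $D=D_1+\dots+D_\ell$. It meets the curve $H$ at infinity in points $p_i\in D_i$, and these give sections $\sigma_1,\dots,\sigma_\ell$. The numbers $e_i=D\cdot D_i$ are
\begin{equation}\label{eq:e}
(9),\quad(6,3),\quad(3,3,3),\quad(2,2,2,2).
\end{equation}

\begin{definition}
Let $\nn=(n_1,\dots,n_\ell)$, $\ell\le 4$, be a sequence of non-negative integers with sum $n\ge1$. Let $Y(\nn)$ be obtained from $Y_\ell$ by blowing up $e_i+n_i$ times at $p_i$ along $D$. Let $X(\nn)$ be the contraction of the strict transform of $D$ to a cusp. Let $C(\nn)\subset X(\nn)$ be the union of the strict transform of $H$ and the exceptional $(-2)$-curves.
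\end{definition}

The surface $X(\nn)$ has trivial canonical sheaf, and it is projective by Lemma~\ref{lem:X} below. The first $e_i$ blow-ups resolve the pencil $P_\ell$. Hence, for $n\le4$,
\[
X(\nn)\setminus C(\nn)=U(\nn):=U\Bigl(\cE_\ell,\sum n_i\sigma_i\Bigr).
\]
The \emph{Dolgachev numbers} $\alpha_i$ of $\nn$ are, for $\ell=1,2,3,4$,
\begin{gather*}
(2,3,6+n_1),\qquad(2,4+n_1,4+n_2),\qquad(3+n_1,3+n_2,3+n_3),\\
(2+n_1,2+n_3;\,2+n_2,2+n_4).
\end{gather*}
The curve $C(\nn)$ is a tree with arms of lengths $\alpha_i-1$. It has one central curve if $\ell\le3$, and two adjacent ones if $\ell=4$.

Write $\nn$ as the cyclic word $\bullet\circ^{n_1}\cdots\bullet\circ^{n_\ell}$. The \emph{dual sequence} $\nn^*=(\ell_1,\dots,\ell_n)$ is obtained by exchanging the colours. Thus $\ell_j$ counts the black letters in the $j$-th gap between white letters. This is the duality of cusps. The \emph{Gabrielov numbers} of $\nn$ are the Dolgachev numbers of $\nn^*$, and they give the type of the cusp of $X(\nn)$ \cite{Na,EW}.

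Up to rotation and reflection there are 38 words with $1\le\ell,n\le4$. They correspond, by their Dolgachev numbers, to the members of the strange duality, and $\nn\mapsto\nn^*$ is that duality. The case $\ell,n\le3$ gives Arnold's 14 singularities, the case $\ell\le3$, $n=4$ the triangle ICIS, and the case $\ell=4$ the virtual singularities. For $\ell\le3$ the singularity is the Kodaira singularity of type II, III or IV with $n_i$ sections through the $i$-th component. For example, $E_{14}$ and $Q_{10}$ correspond to $(1,0,0)$ and $(3)$.

\section{Virtual singularities}\label{sec:virt}

Table~\ref{tab} lists the equations of \cite{ET2,ET3} for the virtual singularities, with the variables renamed. Let $\{g=0\}$ be an affine complete intersection surface with isolated singularities. By its \emph{Milnor fibre} we mean the part of $\{g=\eta\}$ in a ball of radius $R$, where $\eta$ is generic and $0<|\eta|\ll1/R\ll1$.

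All sixteen equations come from the single polynomial
\[
t=uv(u+v-uv).
\]
Let $\cE_*$ be the family of the closures of its fibres in $\PP^1\times\PP^1$. It has sections $\sigma_1,\dots,\sigma_4$ at the points $(0,\infty)$, $(\infty,0)$, $(1,\infty)$, $(\infty,1)$. Put
\[
c=u(1-v),\qquad a=cv,\qquad b=v(a+t).
\]

\begin{table}[h]
\begin{center}\small
\begin{tabular}{|c|c|c|c|c|}
\hline
Name & Equations & $(z,w)$ & $\nn$ & Dual\\
\hline
$J_{3,-1}$ & $z^2+w^3+t^3w^2-t^4z$ & $t^3b,\,t^2a$ & $0,0,1,0$ & $J'_9$\\
$Z_{1,-1}$ & $z^2+tw^3+t^3w^2-t^3z$ & $t^2b,\,ta$ & $0,0,2,0$ & $J'_{10}$\\
$Q_{2,-1}$ & $tz^2+w^3+t^2w^2-t^3z$ & $tb,\,ta$ & $0,0,3,0$ & $J'_{11}$\\
$W_{1,-1}$ & $z^2+zw^2+t^3w^2-t^4w$ & $t^2a,\,tv$ & $1,0,1,0$ & $K'_{10}$\\
$S_{1,-1}$ & $tz^2+zw^2+t^2w^2-t^3w$ & $ta,\,tv$ & $1,0,2,0$ & $K'_{11}$\\
$W^\sharp_{1,-1}$ & $z^2+zw^2+t^3z-t^4w$ & $t^2a,\,tc$ & $0,1,1,0$ & $L_{10}$\\
$S^\sharp_{1,-1}$ & $tz^2+zw^2+t^3z-t^3w$ & $ta,\,tc$ & $0,1,2,0$ & $L_{11}$\\
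$U_{1,-1}$ & $z^2w+zw^2+t^3w-tz^2$ & $-tuv,\,tv$ & $1,0,1,1$ & $M_{11}$\\
\hline
$J'_{2,-1}$ & $ty-w^2,\ z^2+yw+tw^2-t^2z$ & $tb,\,ta$ & $0,0,4,0$ & $J'_{2,-1}$\\
$K'_{1,-1}$ & $ty-w^2,\ z^2+yz+tw^2-t^2w$ & $ta,\,tv$ & $2,0,2,0$ & $K'_{1,-1}$\\
$L_{1,-1}$ & $ty-zw,\ z^2+yw+tw^2-t^2w$ & $ta,\,tv$ & $1,0,3,0$ & $K^\flat_{1,-1}$\\
$K^\flat_{1,-1}$ & $ty-w^2,\ z^2+yz+t^2z-t^2w$ & $ta,\,tc$ & $0,2,2,0$ & $L_{1,-1}$\\
$L^\sharp_{1,-1}$ & $ty-zw,\ z^2+yw+t^2z-t^2w$ & $ta,\,tc$ & $0,1,3,0$ & $L^\sharp_{1,-1}$\\
$M_{1,-1}$ & $wy-z^2,\ z^2+zw-ty+t^3$ & $-tuv,\,tv$ & $1,0,1,2$ & $M_{1,-1}$\\
$M^\sharp_{1,-1}$ & $ty-zw,\ yz+yw-z^2+t^2w$ & $-tuv,\,tv$ & $1,0,2,1$ & $M^\sharp_{1,-1}$\\
$I_{1,-1}$ & $zy-t^3,\ w^2+yw+zw-tz$ & $-tuv,\,tv$ & $1,1,1,1$ & $I_{1,-1}$\\
\hline
\end{tabular}
\end{center}
\caption{The virtual singularities}\label{tab}
\end{table}

\begin{proposition}\label{prop:virt}
Each line of Table~\ref{tab} defines the surface $U(\cE_*,\Sigma)$ with $\Sigma=\sum n_i\sigma_i$.
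\end{proposition}

\begin{proof}
Along $\sigma_1,\dots,\sigma_4$ we have, respectively,
\[
u=O(v^{-2}),\quad v=O(u^{-2}),\quad u-1=O(v^{-1}),\quad v-1=O(u^{-1}).
\]
Hence on every fibre the functions $v,c,uv,a,b$ have the polar divisors
\[
\sigma_1+\sigma_3,\quad\sigma_2+\sigma_3,\quad\sigma_3+\sigma_4,\quad2\sigma_3,\quad3\sigma_3.
\]
Substitute the third column of the table. In the last eight lines the first equation then gives
\[
y/t=a^2,\ v^2,\ av,\ c^2,\ ac,\ u^2v,\ -uv^2,\ uv-u-v.
\]
So each coordinate other than $t$ is $t^m$ times a section of $\cO(m\Sigma)$, where the numbers $m$ are the weights of Section~\ref{sec:kod}. Their polar parts show that, together with $x_0$, these sections form a minimal system of generators of the section ring of every fibre. We take them as the variables $x$. After division by a power of $t$, the remaining equation in each line follows from the definition of $t$ or is one of the identities
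\begin{gather*}
b^2+a^3+t(a^2-b)=0,\qquad a^2+av^2+t(v^2-v)=0,\\
a^2+ac^2+t(a-c)=0.
\end{gather*}
These relations have the degrees of $G$ and stay independent on every fibre. So the equations of the table are $G(t;t,x)=0$.
\end{proof}

\section{Vanishing cycles}\label{sec:van}

An \emph{admissible family} is a family of affine curves $g(t,x)=0$ over a closed disc, with weights and degrees as in Section~\ref{sec:kod}, such that all curves have $n$ distinct points at infinity and those over the boundary circle are smooth. If $\Sigma$ is reduced and the circle is generic, then $G(t;t,x)=0$ is admissible.

After a generic small perturbation of the lower order terms, $t$ becomes a Lefschetz fibration whose fibre is a torus $F_n$ with $n$ punctures. We cut it off at large $|x|$, round the corners, and call the resulting Stein domain the \emph{total space} of the family. The non-generic perturbations lie in a proper analytic subset. Hence the sequence of vanishing cycles is constant in continuous families, up to Hurwitz moves $(V,V')\mapsto(\tau_VV',V)$, where $\tau_V$ is the right-handed Dehn twist. This sequence determines the total space up to Weinstein deformation \cite[Theorem~B]{LVW}. All identifications of Milnor fibres are meant in this sense.

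\begin{lemma}\label{lem:stein}
{\rm(i)} The Milnor fibre of a Kodaira singularity is the total space of the family $G(t;t,x)=0$ over a small disc.

{\rm(ii)} Let $\cE$ be $\cE_\ell$ or $\cE_*$. Over a large disc, replace each $n_i\sigma_i$ by $n_i$ disjoint sections close to $\sigma_i$. The Milnor fibre of $U(\cE,\Sigma)$ is the total space of the resulting admissible family.
\end{lemma}

\begin{proof}
Embed $U=U(\cE,\Sigma)$ by $t$ and the functions $t^mf$, where $f$ runs through a basis of $p_*\cO(m\Sigma)$ for $m=1,2,3$. Let $\varrho$ be the square of the norm. Call a point \emph{bad} if it is singular on the surface or on a fibre $t\neq0$, or if it is critical for $\lambda|t|^2+\varrho$ for some $\lambda\ge0$. Consider domains $\{\varphi(|t|^2,\varrho)\le1\}$ with $\varphi$ convex and increasing, strictly so in $\varrho$. They include the balls and the roundings of $\{|t|\le T,\ \varrho\le R\}$. A continuous family of such domains without bad boundary points gives a Weinstein deformation of their smoothings.

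(i) On a short analytic arc leaving the origin, $\varrho$ has positive and $|t|^2$ has non-negative derivative. By the curve selection lemma, the origin is an isolated bad point. So a Milnor ball can be deformed into $\{|t|\le T,\ \varrho\le R\}$ with $T\ll R\ll1$. The fibre $t=0$ is weighted homogeneous, so $R$ can then be made large.

(ii) The curve selection lemma at infinity gives $T_0$ such that there is no bad point with $|t|\ge T_0$. Put $T=2T_0$. Over $|t|\le T$, choose an equation $\zeta$ of $\sigma_i$ whose differential is an algebraic trivialisation of the conormal bundle. Define $\Sigma^\varepsilon$ near $\sigma_i$ by $\zeta^{n_i}=\varepsilon$, and extend the bases to $\Sigma^\varepsilon$. Outside a compact set, $U^\varepsilon=U(\cE,\Sigma^\varepsilon)$ consists of charts $(\zeta,\nu)$ with $\nu$ large, in which
\[
t=(\zeta^{n_i}-\varepsilon)\nu,\qquad t^mf=\nu^mg_f(t,\zeta,\varepsilon).
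\]
The module $p_*\cO(3\Sigma)$ surjects onto $\bigoplus_{n_i>0}\cO(3\Sigma)|_{\sigma_i}$. So we may assume from the start that for $m=3$ the functions $g_f(t,0,0)$ are constants. They are not all zero. For large $\nu$ and small $\varepsilon$ the terms with $m=3$ dominate $\varrho$, and $\zeta$ is small. There the field $\nu\partial_\nu$ strictly increases $\varrho$ and does not decrease $|t|$. Thus there is an $R_0$, independent of small $\varepsilon$, such that $U^\varepsilon$ has no bad point with $\varrho\ge R_0$. By compactness it has none with $T_0\le|t|\le T$ either.

It follows that the domains $\{|t|^2/T^2+\varrho/R\le1\}\subset U^\varepsilon$ with $R\ge2R_0$ have no bad boundary points. For $\varepsilon=0$ they deform to a large ball in $U$. For $\varepsilon\ne0$ and large $R$ they deform to $\{|t|\le T,\ \varrho\le R\}$.
\end{proof}

Let $m_1,\dots,m_n$ be disjoint meridians of $F_n$ in cyclic order, with one puncture between consecutive ones. Let $\delta$ be a simple closed curve meeting each of them once. For $d\in\ZZ^n$ put $\delta(d)=\prod_j\tau_{m_j}^{d_j}(\delta)$. In a sequence of curves, $m^e$ stands for $e$ copies of $m$.

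\begin{lemma}\label{lem:ell}
{\rm(i)} The family $\cE_\ell$ with its $\ell$ sections removed has the vanishing cycles $(\delta,m_1,\dots,m_\ell)$. For $\ell=1,2,3$ it is a deformation of a fibre of type {\rm II, III, IV} with one section through each component.

{\rm(ii)} Put $r=\lfloor k/2\rfloor+1$ and $r'=\lceil k/2\rceil+1$. A fibre of type ${\rm I}_k^*$, with one section through each component of multiplicity one, deforms to a family with the vanishing cycles
\[
(\delta,\ \delta(1,0,1,0),\ m_1^r,\ m_2,\ m_3^{r'},\ m_4)
\]
in $F_4$. The two punctures next to $m_2$, and likewise those next to $m_4$, belong to the same end of the fibre.
\end{lemma}

\begin{proof}
(i) The function $P_\ell$ has $\ell$ nodes on its zero fibre and one further critical point. This is a maximum inside a real region whose boundary passes once through each node. Its vanishing cycle is the real oval, which meets each of the other vanishing cycles once. For $\ell\le3$, rescaling deforms $P_\ell$ to $-u^3-v^2$, $-v(u^2+v)$ or $-uv(u+v)$.

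(ii) For small $\lambda>0$ consider the closures in $\PP^3$ of the curves
\begin{equation}\label{eq:model}
xy=t,\qquad zw=\lambda t^rx^{r'-r},\qquad x+y+z+w=c.
\end{equation}
They have four fixed points at infinity. For $c=0$ the zero fibre consists of four concurrent lines, and the surface $z(x+y+z)+\lambda x^{r'}y^r=0$ has a singularity $A_{k+1}$. Its resolution has a fibre ${\rm I}_k^*$. The lines in $w=0$ belong to one end and the lines in $z=0$ to the other.

Now let $c>0$ be small, and rescale so that $c=1$. The zero fibre is a quadrilateral. Its nodes on the axes $x,z,y,w$ are smoothed to the orders $r,1,r',1$ in $t$. They give the meridians $m_1,\dots,m_4$ with these multiplicities. The Euler number of ${\rm I}_k^*$ is $k+6$, so exactly two vanishing cycles remain.

For $t\ne0$ the curve is a double cover of $\CC^*_x$, branched where
\[
(1-x-t/x)^2=4\lambda t^rx^{r'-r}.
\]
For $t=1/8$ there are four positive branch points $x_1<x_2<x_3<x_4$. The cycles over $[x_1,x_2]$ and $[x_3,x_4]$ are $m_3$ and $m_1$. The cycle $\delta$ over $[x_2,x_3]$ is the positive real oval, and it meets each $m_j$ once. As $t$ increases past $1/4$, first $x_2$ and $x_3$ collide and become complex conjugate, and then $x_1$ and $x_4$ collide. So the first of the remaining cycles is $\delta$. The second lies over an arc from $x_1$ to $x_4$ which passes $x_2$ and $x_3$ on opposite sides. It is therefore $(\tau_{m_1}\tau_{m_3})^{\pm1}\delta$.

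The two ways around the first critical value give both signs, in pairs $(\delta,\delta')$ and $(\tau_\delta\delta',\delta)$. In the homology of the closed torus, with $\tau_m\delta=\delta+m$, we have
\[
\tau_\delta(\delta+2m)=-(\delta-2m),\qquad\tau_\delta(\delta-2m)=3\delta-2m.
\]
Hence $\delta'=\tau_{m_1}\tau_{m_3}\delta$.
\end{proof}

Let $(e_1,\dots,e_n)$ be the sequence of length $n$ in \eqref{eq:e}. For $n\le3$ put $h=(e_1,\dots,e_n)/3$. We define
\[
\VV(\ell_1,\dots,\ell_n):=(\mathbf{B},\,m_1^{e_1+\ell_1},\dots,m_n^{e_n+\ell_n}),
\]
where
\[
\mathbf{B}=\begin{cases}
(\delta,\ \delta(h),\ \delta(2h)) & \text{if }n\le3,\\
(\delta,\ \delta(1,0,1,0),\ \delta(1,1,1,1),\ \delta(2,1,2,1)) & \text{if }n=4.
\end{cases}
\]
The sequence $\VV(0)$ is a form of the $n$-holed torus relation, cf.\ \cite{KO,HK1}.

\begin{lemma}\label{lem:split}
Let $\Sigma$ be reduced, and suppose that the singular fibres of $\cE$ have types ${\rm I}_m$. Let $V_1,\dots,V_N$ be the vanishing cycles of $\cE\setminus\Sigma$, with multiplicities. For every orientation preserving identification of the fibre with $F_n$ and every $s$, the family $G(t;t,x)=0$ has the vanishing cycles
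\[
(V_1,\dots,V_s,\ \VV(0),\ V_{s+1},\dots,V_N).
\]
\end{lemma}

\begin{proof}
Deform the family to $G(t;t-t_0,x)=0$, where the fibre of $\cE$ over $t_0$ is smooth. For $t\ne t_0$, rescaling $x$ identifies it with the family $G(t;1,x)=0$, which contributes the cycles $V_i$. Near $t_0$ it deforms, by freezing the first argument, to the cone $G(t_0;t-t_0,x)=0$ over a smooth $n$-pointed curve. The path to $t_0$ can be put in any position.

It remains to show that such a cone has the vanishing cycles $\VV(0)$ for every identification of its fibre with $F_n$. Since Teichm\"uller space is connected, one curve and one identification suffice.

For $n=3$ take the cone $t^3=-uv(u+v)$. It deforms to the pull-back of $\cE_3$ under a cyclic triple cover branched at a regular value. By Lemma~\ref{lem:ell}(i) we get three copies of $(\delta,m_1,m_2,m_3)$. Moving the meridians to the right gives $\VV(0)$. For $n=4$ take the cone $xy=t^2$, $zw=\lambda t^2$, $x+y+z+w=0$. It deforms to a double cover of \eqref{eq:model} with $k=0$. We get two copies of $(\delta,\delta(1,0,1,0),m_1,\dots,m_4)$, and again $\VV(0)$.

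For $n\le2$, note that the above triple cover is a rational elliptic surface with a smooth fibre at infinity and three disjoint sections. Contract $n$ of them. The anticanonical model of the result is a del Pezzo surface $\widehat G(t,t',x)=0$ of degree $n$, where $t,t'$ span the pencil and $t'=0$ is the fibre at infinity. Letting $t'$ go from $1$ to $0$ deforms our family to a cone. So the vanishing cycles arise from those for $n=3$ by filling in $3-n$ punctures, which gives $\VV(0)$.
\end{proof}

Consider a Kodaira singularity of type ${\rm I}_k^*$ with Dolgachev numbers $(\alpha_1,\alpha_2;\alpha_3,\alpha_4)$. This means that $\alpha_i-2$ sections meet the $i$-th component of multiplicity one, and that the two pairs belong to the two ends. For $k=0$ any pairing may be taken. Form the cyclic word
\begin{equation}\label{eq:word}
\bullet^{r}\ \circ^{\alpha_1-2}\bullet\circ^{\alpha_2-2}\ \bullet^{r'}\ \circ^{\alpha_3-2}\bullet\circ^{\alpha_4-2}.
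\end{equation}
Let $\ell_j$ be the number of black letters in the $j$-th gap between white letters. Let $d_j$ count how many of the two blocks $\bullet^r$, $\bullet^{r'}$ lie in this gap, so that $\sum d_j=2$.

\begin{proposition}\label{prop:van}
{\rm(i)} Let $\nn$ be one of the 38 sequences. The Milnor fibre of the corresponding singularity and the Milnor fibre of $U(\nn)$ are both the total space of the Lefschetz fibration with vanishing cycles $(\delta,\VV(\nn^*))$.

{\rm(ii)} The Milnor fibre of a Kodaira singularity of type ${\rm I}_k^*$ is the total space of the Lefschetz fibration with vanishing cycles $(\delta,\delta(d),\VV(\ell_1,\dots,\ell_n))$.
\end{proposition}

\begin{proof}
The polynomials $uv(u+v-uv-s)$, $0\le s\le1$, have the same four points at infinity and bounded critical values. They join $\cE_*$ to the family defined by $-P_4$. By Proposition~\ref{prop:virt} and Lemmas~\ref{lem:stein} and \ref{lem:ell}, every Milnor fibre in (i) is therefore the total space obtained from $\cE_\ell$ with $n_i$ parallel copies of $\sigma_i$.

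Passing to parallel copies changes the fibre only in small discs around the punctures. So the vanishing cycles of $\cE_\ell$ minus these sections are $\delta$ and $\ell$ meridians, with $n_i$ punctures between consecutive ones. We can identify the fibre with $F_n$ so that this sequence becomes $(\delta,m_1^{\ell_1},\dots,m_n^{\ell_n})$. Now apply Lemma~\ref{lem:split} with $s=1$. Part (ii) follows in the same way from Lemma~\ref{lem:ell}(ii), with $s=2$.
\end{proof}

\section{Derived categories of contractions}\label{sec:con}

From now on all categories are $\CC$-linear and carry their dg enhancements. Functors are derived, and $\Hom$ denotes the complex of morphisms. Consider a commutative square of projective schemes
\[
\begin{CD}
D @>i>> Y\\
@VqVV @VV{\pi}V\\
Z @>j>> X.
\end{CD}
\]
Here $Y$ and $Z$ are smooth, $D$ is an effective divisor, $j$ is a closed embedding, $\pi^{-1}(Z)=D$ as sets, and $\pi$ is an isomorphism over $X\setminus Z$. Put $J_m=\pi_*\cO_Y(-mD)$ for $m\ge1$ and $J_m=\cO_X$ for $m\le0$. We assume:
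\begin{itemize}
\item[(a)] each $J_m$ is a sheaf, and $J_1$ is the ideal of $Z$;
\item[(b)] the $\cO_X$-algebra $B=\bigoplus_{m\in\ZZ}J_ms^{-m}$ is finitely generated.
\end{itemize}

Let $\widehat\cA$ be the category of triples $a=(E,V,\psi)$, where $E\in D_{\rm qc}(Y)$, $V\in D_{\rm qc}(Z)$, and $\psi\colon q^!V\to i^!E$. Its morphisms are the homotopy fibre products
\[
\Hom(a,a')=\Hom(E,E')\times_{\Hom(q^!V,\,i^!E')}\Hom(V,V').
\]
The functors $q^!$ and $i^!$ differ from the pull-backs by a shift and a line bundle. So $\widehat\cA$ is compactly generated, and its compact objects form the subcategory $\cA$ where $E$ and $V$ are perfect. Let $\rho(a)$ be the fibre of $\psi$. Let $\Psi(a)\in D_{\rm qc}(X)$ be the homotopy pushout of
\[
\pi_*E\longleftarrow j_*q_*q^!V\longrightarrow j_*V.
\]
The functor $\Psi$ maps $\cA$ to $D^b\coh X$. It has the right adjoint $\Psi^!H=(\pi^!H,j^!H,{\rm can})$.

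For $G\in\Perf Z$, let $P(G)$ be the triple $(i_*q^!G,G,{\rm unit})$. Then $\Hom(P(G),a)=\Hom(G,V)$ and $\Psi P(G)=j_*G$. For $F\in D^b\coh D$, let $\kappa(F)$ be the cone of the natural map $(i_*F,0,0)\to P(q_*F)$. We obtain
\[
\Hom(\kappa(F),a)=\Hom(F,\rho(a)),\qquad\Psi\kappa(F)=0.
\]
Let $\cK\subset\cA$ be the thick subcategory generated by the objects $\kappa(F)$.

The category $\cA$ is a gluing in the sense of Kuznetsov and Lunts \cite{KL}. The next statement is a variant of a theorem of Efimov \cite{Ef}, who assumes $J_m=J_1^m$. That condition fails for the cusps with $-D^2\le2$, so we give a direct proof.

\begin{theorem}\label{thm:desc}
The functor $\Psi$ induces an equivalence $\cA/\cK\simeq D^b\coh X$.
\end{theorem}

\begin{proof}
The orthogonal $\cK^\perp\subset\widehat\cA$ consists of the triples with $\psi$ invertible. Let $a\to La$ be the localisation onto $\cK^\perp$. Its fibre lies in the localising subcategory $\widehat\cK$ generated by $\cK$, so $\Psi La=\Psi a$. For $a,a'\in\cA$ we have $\Hom_{\cA/\cK}(a',a)=\Hom(a',La)$ by \cite{Ne}. Full faithfulness thus means that
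\begin{equation}\label{eq:unit}
La\longrightarrow\Psi^!\Psi a
\end{equation}
is invertible for $a\in\cA$. It suffices to prove this for the $V$-components. Indeed, the cone on the $E$-components is then killed by $i^!$. It is also supported on $D$, so it is zero.

Grade $B$ by $\deg s=1$. The sheaf $\mathcal N=\bigoplus_{m\ge0}(\cO_Y((m+1)D)/\cO_Y)s^m$ is a graded module over the pull-back of $B$. For $a\in\widehat\cA$, let $H(a)$ be the homotopy pushout of the complexes of graded $B$-modules
\[
\pi_*(E\otimes\mathcal N)[-1]\longleftarrow j_*q_*q^!V\otimes\CC[s]\longrightarrow j_*V\otimes\CC[s].
\]
The left arrow is given by $\psi$ in degree $0$. The complex $H(a)$ lives in internal degrees $\ge0$. The colimit of its components under $s$ is the local cohomology $\Gamma_Z\Psi(a)$.

Fix $G\in\Perf Z$. With $(m)$ denoting the shift of the internal grading, put
\[
\Phi_m(a)=\Hom_B(j_*G\otimes\CC[s],\,H(a)(m)),\qquad\Phi(a)=\colim_m\Phi_m(a).
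\]
Inverting $s$ gives the second of two natural maps
\begin{equation}\label{eq:two}
\Hom(G,V)\longrightarrow\Phi(a)\longrightarrow\Hom(j_*G,\Psi a),
\end{equation}
whose composite is induced by $j_*V\to\Psi a$. We prove three claims.

(1) \emph{For $a\in\cA$ the second map is invertible.} By (b), the algebra $B$ is Noetherian. So morphisms out of the coherent complex $j_*G\otimes\CC[s]$ commute with the colimit of the uniformly bounded complexes $H(a)(m)$.

(2) \emph{The functor $\Phi$ commutes with direct sums.} Let $\overline B=B/sB$ and $\overline H=H(a)\otimes_B\overline B$. Put $N=\cO_D(D)$. By (a), $\overline B_0=\cO_Z$ and $\overline B_{-m}=q_*N^{-m}$ for $m\ge1$. The cone of $\Phi_{m-1}(a)\to\Phi_m(a)$ is
\begin{equation}\label{eq:gr}
\Hom_{\overline B}(G,\overline H(m)).
\end{equation}
Killing the highest internal degree at each step, we write $G$ as a colimit of successive extensions of modules $\overline B\otimes_ZQ_w$, $w\ge0$, where $Q_w$ sits in internal degree $-w$. Each $Q_w$ is perfect because $Z$ is smooth. The $w$-th term contributes $\Hom_Z(Q_w,\overline H_{m-w})$ to \eqref{eq:gr}, and this is zero for $w>m$. So \eqref{eq:gr} commutes with direct sums and vanishes for $m<0$. Hence $\Phi_{-1}(a)=\lim_{m\to-\infty}\Phi_m(a)$. This limit is zero, since the tower $H(a)(m)$ is eventually zero in each internal degree. The claim follows by induction on $m$.

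(3) \emph{If $\psi$ is invertible, the first map is invertible.} In this case $\overline H_0=V$. For $m\ge1$, Grothendieck duality gives
\[
\overline H_m=q_*(q^!V\otimes N^m)=\mathcal{H}om_Z(\overline B_{-m},V),
\]
and the duality pairing is the action $\overline B_{-m}\otimes\overline H_m\to\overline H_0$. So $\overline H$ is the $\overline B$-module coinduced from $V$. Thus \eqref{eq:gr} equals $\Hom(G,V)$ for $m=0$ and vanishes otherwise.

By (1) and (2), the functor $\Phi$ kills $\widehat\cK$. For $a\in\cA$ we therefore get
\[
\Hom(G,V(La))\overset{(3)}{=}\Phi(La)=\Phi(a)\overset{(1)}{=}\Hom(G,j^!\Psi a).
\]
By the naturality of \eqref{eq:two}, this is the map induced by \eqref{eq:unit}. So $\Psi$ is fully faithful on $\cA/\cK$.

Its image contains the objects $j_*G$, and hence all objects supported on $Z$. Every coherent sheaf on $X$ maps to some $\pi_*E$, with $E$ coherent and the cone supported on $Z$. So $\Psi$ is essentially surjective.
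\end{proof}

\section{Homological mirror symmetry}\label{sec:hms}

Let $Y$ be a smooth projective rational surface with an anticanonical cycle $D=D_1+\dots+D_n$, where now $n$ is arbitrary. The pair $(Y,D)$ is \emph{distinguished} if there are smooth points $p_j\in D_j$ of $D$ such that
\[
\mathcal L|_D\cong\cO_D\Bigl(\sum_j(\mathcal L\cdot D_j)p_j\Bigr)\quad\text{for all }\mathcal L\in\operatorname{Pic}Y.
\]
Every deformation class contains exactly one distinguished pair \cite[Sect.~2.2]{HK1}. We assume that $D^2<0$ and that $D\cdot D_j\le0$ for all $j$. This says that $D$ is the exceptional curve of the minimal resolution of a cusp. The pairs $(Y(\nn),D)$ have all these properties, because $H$ and the exceptional curves meet $D$ only in the marked points.

Let $d\in\ZZ_{\ge0}^n$ have sum $0$ or $2$. The linear system of $\cO_D(\sum d_jp_j)$ defines a morphism $q\colon D\to Z$, where $Z$ is a point or $\PP^1$.

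\begin{lemma}\label{lem:X}
Gluing $Y$ to $Z$ along $q$ gives a projective surface $X=X(Y,D,d)$, and the assumptions of Section~\ref{sec:con} hold.
\end{lemma}

\begin{proof}
Let $A$ be ample. Since $D$ is negative definite, for small rational $\varepsilon>0$ there are $a_j>0$ with $(A+\sum a_jD_j)\cdot D_i=\varepsilon d_i$. A multiple $\mathcal L$ of this divisor is nef and big. It has degree zero exactly on the curves $D_j$ with $d_j=0$. Its restriction to $D$ is a pull-back from $Z$, because the pair is distinguished. By Kawamata--Viehweg vanishing, $H^1(\mathcal L^m(-D))=0$ for $m\ge1$. So $\mathcal L$ is semiample and defines the contraction $Y\to Y'$ of these curves.

The divisor $-D=K_Y$ is nef over $Y'$. Hence the higher direct images of $\cO(-mD)$ vanish for $m\ge1$. Since $\cO_D(-2D)$ is globally generated, $-D$ is semiample over $Y'$, and its relative section algebra is finitely generated. If $d=0$, put $X=Y'$. Otherwise $q$ factors through a finite map from the image of $D$ in $Y'$ onto $\PP^1$. Let $X$ be the pinching of $Y'$ along this map \cite{Fe}. The ideal of $Z$ is then the direct image of $\cO(-D)$, and a power of $\mathcal L$ descends to an ample bundle. Since $Y'\to X$ is finite, (a) and (b) follow.
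\end{proof}

We write $\cW(M)$ for the split-closed derived wrapped Fukaya category of $M$, and $\cF(M)$ for the thick subcategory generated by the compact exact Lagrangians. We use two known results.

\begin{itemize}
\item[(F1)] \cite[Theorem~B]{LP} There is an equivalence $\cW(F_n)\simeq D^b\coh D$ which sends $\delta$ to $\cO_D$ and $m_j$ to $\cO_{p_j}$. Dehn twists correspond to spherical twists \cite{Se}, so $\delta(d)$ corresponds to $\cO_D(\sum d_jp_j)$.

\item[(F2)] Let $M$ be the total space of a Lefschetz fibration with fibre $F$ and graded vanishing cycles $V_1,\dots,V_N$. Form the directed category in which $\Hom(V_r,V_s)$ is that of $\cW(F)$ for $r<s$, is $\CC$ for $r=s$, and is zero for $r>s$. Its derived category $\cA$ is the Fukaya--Seidel category, the generators being the thimbles. Up to direct summands, $\cW(M)$ is the quotient of $\cA$ by the image of the left adjoint of the tautological functor $\cA\to\cW(F)$. This is the localisation theorem of Abouzaid and Seidel; see \cite[Sect.~18]{Se}, \cite[Corollary~1.17, Theorem~1.20]{GPS} and \cite[Sect.~4]{HK1}.
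\end{itemize}

A \emph{standard collection} on $Y$ is a full exceptional collection obtained as follows. Start with the usual line bundles $\cO,\dots$ on $\PP^2$ or a Hirzebruch surface. At a blow-up $\beta$ with exceptional curve $\Gamma$, replace a collection $\mathfrak E$ by $(\beta^*\mathfrak E,\cO_\Gamma)$. Finally apply mutations. Every $Y$ has a standard collection of line bundles \cite[Sect.~2.3]{HK1}. Their restrictions to $D$ correspond to curves by (F1), so the following theorem always applies.

\begin{theorem}\label{thm:hms}
Let $E_1,\dots,E_N$ be a standard collection on $Y$. Let $\VV=(V_1,\dots,V_N)$ be curves in $F_n$ which correspond to the objects $i^*E_r$. Let $M$ be the total space of the Lefschetz fibration with vanishing cycles
\[
(\delta,\VV)\ \text{ if }d=0,\qquad(\delta,\delta(d),\VV)\ \text{ if }\textstyle\sum d_j=2,
\]
with the grading induced from $F_n$. Put $X=X(Y,D,d)$. Then
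\[
\cW(M)\simeq D^b\coh X,\qquad\cF(M)\simeq\Perf X.
\]
\end{theorem}

\begin{proof}
Let $\cA$ be the category of Section~\ref{sec:con}. On $Z$ take the collection $(G_r)=(\cO)$ or $(\cO,\cO(1))$. The objects $(0,G_r\otimes\omega_Z,0)$, followed by the objects $(E_r\otimes\omega_Y,0,0)$, form a full exceptional collection of $\cA$. Since $\omega_D$ is trivial, $\rho$ sends them, up to shifts, to $q^*G_r$ and $i^*E_r$. By (F1) these are the vanishing cycles of $M$.

The functor $\rho$ is an isomorphism on the morphisms from an earlier to a later member. For a member from $Z$ and a member from $Y$ this holds by the definition of $\cA$. For two members from $Z$ it says that $H^*(\PP^1,\cO(1))=H^*(D,\cO_D(\sum d_jp_j))$. For two members from $Y$, with $r<s$, the fibre of the map is $\Hom(E_r,E_s\otimes\omega_Y)$. This is Serre dual to $\Hom(E_s,E_r)=0$.

So $\cA$ is the category in (F2), the tautological functor is $\rho$, and its left adjoint is $\kappa$. Theorem~\ref{thm:desc} gives $\cW(M)\simeq\cA/\cK\simeq D^b\coh X$.

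A compact Lagrangian has finite-dimensional Floer cohomology with every object. Testing against skyscraper sheaves shows that its mirror is perfect. So $\cF(M)\subset\Perf X$.

For the converse, note that a standard collection is mutation equivalent to its tensor product with any line bundle. For $\PP^2$ and Hirzebruch surfaces this is classical. It follows in general by induction, because $(\beta^*\mathfrak E,\cO_\Gamma)$ mutates to $(\cO_\Gamma(-1),\beta^*\mathfrak E)$ and then to $(\beta^*\mathfrak E,\cO_\Gamma)\otimes\cO(\Gamma)$. Hence any line bundle on $Y$ can be made the first member by mutations. Likewise any line bundle on $Z$ can be made the last member of the collection on $Z$.

Let $Q$ be ample on $X$, and write $\omega^\bullet$ for dualising complexes. For $m\in\ZZ$ consider
\[
a_m=(\pi^*Q^m\otimes\omega_Y^\bullet,\ j^*Q^m\otimes\omega_Z^\bullet,\ {\rm can}).
\]
Mutations correspond to Hurwitz moves. So we may assume that the two components of $a_m$ are adjacent thimbles. Their vanishing cycles are isomorphic up to shift. They are therefore isotopic, since ranks of Floer cohomology compute geometric intersection numbers. The two thimbles thus form a matching sphere. This sphere is the cone of the morphism given by the isomorphism of the vanishing cycles \cite[Proposition~18.21]{Se}, and that cone is $a_m$ up to shift.

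Hence all objects $\Psi(a_m)=Q^m\otimes\Psi(a_0)$ lie in $\cF(M)$. They generate a thick tensor ideal of $\Perf X$ with support $X$. By \cite{Th} this ideal is $\Perf X$.
\end{proof}

\section{Strange duality}\label{sec:sd}

For a member $S$ of the strange duality with sequence $\nn$, we write $M_S$ for its Milnor fibre and put $X_S=X(\nn)$, $C_S=C(\nn)$.

\begin{theorem}\label{thm:main}
Let $S$ be one of the 14 exceptional unimodal singularities, the 8 triangle ICIS, the 8 virtual bimodal singularities, or the 8 virtual quadrangle ICIS. Let $S^*$ be its strange dual. Then $M_S$ is the Milnor fibre of the affine surface $X_S\setminus C_S$, and
\[
\cW(M_S)\simeq D^b\coh X_{S^*},\qquad\cF(M_S)\simeq\Perf X_{S^*}.
\]
\end{theorem}

\begin{proof}
The first statement is contained in Proposition~\ref{prop:van}(i). On $Y(\nn^*)$ take the standard collection which begins with the pull-backs of
\[
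\cO,\ \cO(1),\ \cO(2)\qquad\text{or}\qquad\cO,\ \cO(1,0),\ \cO(1,1),\ \cO(2,1),
\]
and continues with the structure sheaves of the total transforms of the exceptional curves. The line bundles restrict to the objects corresponding to $\mathbf B$. The other members restrict to $e_j+\ell_j$ copies of $\cO_{p_j}$. So this collection corresponds to $\VV(\nn^*)$. The claim follows from Proposition~\ref{prop:van}(i) and Theorem~\ref{thm:hms} with $d=0$.
\end{proof}

In particular, the Dolgachev numbers of $S$ give the type of the singular point of its mirror.

\begin{theorem}\label{thm:series}
Let $S$ be a Kodaira singularity of type ${\rm I}_k^*$, $k\ge0$, and degree at most $4$, that is, a member of one of the series
\begin{gather*}
J_{3,k},\ Z_{1,k},\ Q_{2,k},\ W_{1,k},\ W^\sharp_{1,k},\ S_{1,k},\ S^\sharp_{1,k},\ U_{1,k},\\
J'_{2,k},\ K'_{1,k},\ K^\flat_{1,k},\ L_{1,k},\ L^\sharp_{1,k},\ M_{1,k},\ M^\sharp_{1,k},\ I_{1,k}.
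\end{gather*}
Define $\ell_j$ and $d_j$ by the word \eqref{eq:word}, and put $X=X(Y(\ell_1,\dots,\ell_n),D,d)$. Then the Milnor fibre $M_S$ satisfies $\cW(M_S)\simeq D^b\coh X$ and $\cF(M_S)\simeq\Perf X$.
\end{theorem}

\begin{proof}
Use the same collection, Proposition~\ref{prop:van}(ii), and Theorem~\ref{thm:hms}.
\end{proof}

\begin{example}
For the virtual singularity $J'_{2,-1}$ we have $\nn^*=(4,0,0,0)$. The cycle $D\subset Y(4,0,0,0)$ has the self-intersection numbers $-6,-2,-2,-2$, and the mirror is obtained by contracting it. For the quadrangle singularity $J'_{2,0}$, the word \eqref{eq:word} gives the same surface $Y(4,0,0,0)$ and $d=(2,0,0,0)$. Its mirror is obtained by contracting the three $(-2)$-curves of $D$ and folding the $(-6)$-curve two-to-one onto a line.
\end{example}

Theorem~\ref{thm:hms} applies to cusps of any multiplicity. The last result shows that its mirrors leave singularity theory as soon as the cusp is not a complete intersection.

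\begin{theorem}\label{thm:end}
In Theorem~\ref{thm:hms} let $d=0$ and $-D^2\ge5$. Then $M$ is not deformation equivalent to a smooth affine variety, nor to a Milnor fibre of an isolated singularity.
\end{theorem}

\begin{proof}
Let $x\in X$ be the cusp and $\ell=-D^2$ its multiplicity. The thimble $T$ of the first vanishing cycle corresponds, up to shift, to $\Psi(0,\CC,0)=\cO_x[2]$. So $HW^*(T,T)\cong\Ext^*_X(\cO_x,\cO_x)$ as algebras. The tangent cone of the cusp is Gorenstein with $h$-vector $(1,\ell-2,1)$ \cite{La,Sa}, and hence Koszul \cite{Fr}. Therefore this algebra is generated in degree one and has the Poincar\'e series
\[
\frac{(1+z)^2}{1-(\ell-2)z+z^2}.
\]
For $\ell\ge5$ its growth is exponential.

A product of $m$ elements from a fixed finite set has action $O(m)$, cf.\ \cite{AM}. So the action filtration on $HW^*(T,T)$ grows exponentially. By McLean \cite{Mc}, this filtration grows at most polynomially if $M$ is a smooth affine variety, or if its contact boundary is the link of an isolated singularity.
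\end{proof}

The cusps given by $\nn$ and $\nn^*$ have $-D^2=n$ and $-D^2=\ell$. So the mirrors on both sides of a pair of dual cusps can be Milnor fibres or affine varieties only if $\ell,n\le4$. These are the 38 cases of Arnold, Ebeling and Wall.

\end{document}
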